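\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}
\newcommand{\Om}{\Omega}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rre}{Re}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Echoes of the Bergman kernel]{Echoes and undecidability for the Bergman kernel on pseudoconvex domains of finite type}
\author{Claude}
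\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the sharp pointwise estimates for the derivatives of the Bergman kernel, known on several classes of finite type domains, have no analogue in general. On an explicit polynomial domain in $\C^7$, the kernel between a point near the boundary and its rotations has the same singularity exponent as on the diagonal for a dense set of angles, and a smaller one for almost every angle. Hence no estimate by a semialgebraic, subanalytic or other o-minimal gauge is sharp. On a second fixed domain, no algorithm can determine the singularity exponent between two given algebraic arcs. Both domains are $h$-extendible, and are strongly pseudoconvex off one circle.
\end{abstract}

\subjclass{Primary 32A25, Secondary 32T25, 32A36, 03D35, 03C64}
\maketitle

\section{Introduction}

Suppose that $\Om\subset\C^n$ is a smoothly bounded pseudoconvex domain of finite type, and write $K(p,q)$ for its Bergman kernel. The kernel is smooth on $\bar\Om\times\bar\Om$ away from the boundary diagonal \cite{Be86,Bo87}. The $L^p$-Sobolev and H\"older theory of the Bergman projection rests on finer information, namely the size of
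\[
[K]_N(p,q):=\max_{|\beta|\le N}|\p_p^\beta K(p,q)|
\]
when $p$ and $q$ approach the same boundary point. Two basic questions arise.
\begin{enumerate}
\item Is there an explicit gauge $\Theta(p,q)$ such that $[K]_N\le C_N\Theta^{-N-C}$ for all $N$, with the correct rate of growth in $N$?
\item Can this rate be computed from a defining function?
\end{enumerate}
Estimates of this kind, with a gauge built from finitely many derivatives of a defining function, are known in the following cases:
\begin{enumerate}[ 1.]
\item strongly pseudoconvex domains \cite{Fe74};
\item finite type domains in $\C^2$ \cite{Mc89,NRSW};
\item convex domains of finite type \cite{Mc94};
\item Levi forms with comparable eigenvalues \cite{Ko02};
\item decoupled domains and locally diagonalizable Levi forms \cite{Mc91,NS06,CD06}.
\end{enumerate}
Khanh and Raich \cite{KR} proposed to derive such estimates from anisotropic dilations, with the aim of covering all $h$-extendible domains. These are the domains on which the Catlin and D'Angelo multitypes agree at every boundary point \cite{Yu94}.

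General finite type domains are known to be more complicated than the classes above. Herbort \cite{He83} found logarithmic factors in the kernel on the diagonal. Nagel and Stein \cite{NS06} showed that the Kohn Laplacian on decoupled domains calls for more than one metric. Recently Du \cite{Du} used a singular curve to disprove sup-norm estimates for $\bar\p$, and Edigarian \cite{Ed} found finite type points that are not peak points. These results leave open the possibility that some more elaborate formula describes the kernel off the diagonal.

In this paper we answer both questions in the negative, already for $h$-extendible domains with polynomial defining functions. We measure the kernel by an exponent which ignores constants, logarithms and fixed volume factors.

\begin{definition}
Let $p_r,q_r$, $r\to0^+$, be arcs in $\Om$ whose distances to $b\Om$ are both comparable to $\delta=\delta(r)\to0$. Their \emph{singularity exponent} is
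\[
\kappa(p_r,q_r)=\limsup_{N\to\infty}\frac1N\,\limsup_{r\to0}\frac{\log [K]_N(p_r,q_r)}{\log(1/\delta)}.
\]
\end{definition}

Cauchy's estimates give $\kappa\le1$, and the value $1$ is the one taken on the diagonal. A gauge that answers Question 1 must have size $\delta^{\kappa}$ along the arcs, up to factors $\delta^{o(1)}$.

Throughout the paper, $\omega=(3+4i)/5$. This number has modulus one. It is not an algebraic integer, so it is not a root of unity. For the first theorem, write the points of $\C^7$ as $(Z,w)$, where $Z=(s,z)$ and $z=(\sigma_0,\sigma_1,\sigma_2,\sigma_3,x)$, and put
\begin{align*}
P(Z)={}&|s|^{16}|x|^2\Big(\sum_{j=0}^3|\sigma_j|^6+2\Rre\big(\sigma_0^3\bar\sigma_1^3+\omega\sigma_1^3\bar\sigma_2^3+\sigma_2^3\bar\sigma_3^3+\sigma_3^3\bar\sigma_0^3\big)\Big)+|s|^{22}\Big|\sum_{j=0}^3\sigma_j\Big|^2\\
&+A\Big(|s|^{14}\big(|\sigma_0\sigma_2|^2+|\sigma_1\sigma_3|^2\big)|Z|^6+|s|^{24}+|z|^{24}\Big)+|Z|^{26}.
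\end{align*}

\begin{theorem}\label{main1}
For large $A$, the set $\Om=\{|w|^2+P(Z)<1\}\subset\C^7$ is a smoothly bounded, pseudoconvex, $h$-extendible domain. There is a semialgebraic arc $p_r$ in $\Om$, at distance comparable to $\delta=r^{311}$ from $b\Om$, with the following property. For $|u|=1$, let $p_r(u)$ be obtained from $p_r$ by multiplying the coordinate $x$ by $u$. Then
\[
\kappa(p_r(u),p_r)=1\quad\text{if } u=\omega^j,\ j\in\Z,\qquad\qquad
\kappa(p_r(u),p_r)\le\frac{310}{311}\quad\text{for almost every }u.
\]
\end{theorem}

So the diagonal singularity has infinitely many echoes, one for each power of $\omega$. No tame formula can locate them. In the next statement, ``definable'' covers semialgebraic functions, globally subanalytic functions, and anything built from them with logarithms, real powers, infima and suprema \cite{vdD}.

\begin{corollary}\label{cor1}
Let $\Om$ be as in Theorem \ref{main1}, and let $\Theta:\Om\times\Om\to(0,1]$ be definable in an o-minimal expansion of the real field. Suppose that $[K]_N\le C_N\Theta^{-N-C}$ for all $N$. Then for each $\eps>0$ and all but finitely many $u$,
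\[
\Theta(p_r(u),p_r)\le\delta^{1-\eps}\qquad\text{for small } r.
\]
In particular, for almost every $u$ and all large $N$, the estimate exceeds the true size of $[K]_N(p_r(u),p_r)$ by at least a factor $\delta^{-N/400}$ as $r\to0$.
\end{corollary}

The corollary also covers estimates with finitely many definable metrics or radii, since $\Theta$ can be taken to be their minimum. Our second theorem shows that an algorithm does no better than a formula.

\begin{theorem}\label{main2}
There are a smoothly bounded, pseudoconvex, $h$-extendible domain $\Om$, defined by a polynomial with rational coefficients, a number $\theta<1$, and algebraic arcs $p^g_r$ in $\Om$, given by an explicit formula in $g\in SL_4(\Z)$, with the following properties. For every $g$,
\[
\text{either}\quad \kappa(p^g_r,p^{\mathrm{Id}}_r)=1\quad\text{or}\quad \kappa(p^g_r,p^{\mathrm{Id}}_r)\le\theta,
\]
and no algorithm with input $g$ decides which alternative holds.
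\end{theorem}

Both theorems come from one construction, which turns the orbits of finitely many partial isometries into singularities of a Bergman kernel.

\begin{definition}\label{def:system}
A \emph{system} is a finite list of pairs $(\gamma_\alpha,E_\alpha)$, $\alpha=1,\dots,m$, where $\gamma_\alpha\in U(k)$ and $E_\alpha\subset\C^k$ is a complex subspace. Let $u,u'\in\C^k$ be unit vectors. An \emph{$(N,\eps)$-chain} from $u$ to $u'$ is a sequence $u=v_0,v_1,\dots,v_J$, with $J\le N$ and $|v_J-u'|\le\eps$, such that for each $j$ there is an $\alpha$ with
\[
v_j=\gamma_\alpha v_{j-1},\ \ \dist(v_{j-1},E_\alpha)\le\eps,\qquad\text{or}\qquad
v_{j-1}=\gamma_\alpha v_j,\ \ \dist(v_j,E_\alpha)\le\eps.
\]
The vectors $u,u'$ are \emph{equivalent} if there is an $(N,0)$-chain from $u$ to $u'$ for some $N$. They are \emph{$b$-separated} if, for all large $N$, there is no $(N,N^{-b})$-chain from $u$ to $u'$.
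\end{definition}

\begin{theorem}\label{main3}
Fix a system and an integer $M\ge9$. Put $n=3m+k+3$ and $\nu=2M^2+2M-1$. There is a smoothly bounded, pseudoconvex, $h$-extendible domain $\Om\subset\C^n$, with a polynomial defining function, which is strongly pseudoconvex off a circle. It contains arcs $p_r(u)$, indexed by the unit vectors $u\in\C^k$, at distance comparable to $\delta=r^\nu$ from $b\Om$, such that the following hold for small $r$.
\begin{enumerate}[\rm(i)]
\item If $u$ and $u'$ are equivalent, there is an integer $a$ such that
\[
[K]_{N+a}(p_r(u'),p_r(u))\ge c_N\,\delta^{-N}\qquad\text{for every }N.
\]
\item If $u$ and $u'$ are $b$-separated for some $b\le M-8$, then
\[
[K]_{N}(p_r(u'),p_r(u))\le C_N\,\delta^{-(1-1/\nu)(N+2n)}\qquad\text{for every }N.
\]
\end{enumerate}
\end{theorem}

The idea is as follows. Close to the degenerate circle there is a network of complex curves along which the defining function is almost constant. These curves cross at nodes, and going around a cycle of the network applies $\gamma_\alpha$ to a transversal variable. A holomorphic function of polynomial growth cannot become negligible across finitely many nodes, and this gives (i). Conversely, every short path for the Levi form has to follow the network. Together with an off-diagonal decay estimate, this gives (ii).

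\begin{remark}
The boundary points nearest to $p_r(u)$ are strongly pseudoconvex, but they converge to a degenerate point. There is therefore no conflict with estimates obtained from a dilation at the nearest boundary point, as in \cite[Theorem 1.2]{KR}, provided that the constants may depend on that point. Our theorems concern gauges that serve for derivatives of all orders. We do not decide whether a sharp tame bound exists for each fixed order. Nor do we characterize the finite type domains on which the Bergman projection is bounded on $L^p$.
\end{remark}

Section \ref{sec:domain} constructs the domains. Section \ref{sec:kernel} contains the estimates on the Bergman kernel. Theorem \ref{main3} is proved in Section \ref{sec:main3}, Theorem \ref{main1} and Corollary \ref{cor1} in Section \ref{sec:main1}, and Theorem \ref{main2} in Section \ref{sec:main2}. The Appendix states the main results that we quote.

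We write $L_f(v)=\sum f_{j\bar l}\,v_j\bar v_l$ for the Levi form of a function $f$. The constants in $\les$, $\ges$ and $\approx$ may depend on the system, on $M$, on orders of derivatives and on $u,u'$. They never depend on $r$ or on a summation index.

\section{The domains and their Levi forms}\label{sec:domain}

\subsection{The defining function}
Fix a system and an integer $M\ge9$. Take the graph made of $m$ cycles of length four, $(0,\alpha_1,\alpha_2,\alpha_3)$ for $\alpha=1,\dots,m$, which share only the vertex $0$. It has no triangles. Let $I$ be its vertex set, and let $\mathcal N(i)$ consist of $i$ and its neighbors. A \emph{non-edge} is a pair of distinct vertices that are not adjacent. The edges $\{\alpha_1,\alpha_2\}$ are called \emph{marked}. Set
\[
\gamma_{\alpha_2\alpha_1}=\gamma_\alpha,\qquad \gamma_{\alpha_1\alpha_2}=\gamma_\alpha^{-1},\qquad \gamma_{ij}=\mathrm{Id}\ \text{ for all other } j\in\mathcal N(i).
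\]
Thus $\gamma_{ji}=\gamma_{ij}^*$. Let $\Pi_\alpha$ be the orthogonal projection onto $E_\alpha^\perp$. For $z=(\sigma,x)\in\C^I\times\C^k$, define
\begin{gather*}
y_i=\sum_{j\in\mathcal N(i)}\sigma_j^3\gamma_{ij}x,\qquad
Q=\sum_{i\in I}\sum_{j\in\mathcal N(i)}\sigma_j^3\bar\sigma_i^3\la\gamma_{ij}x,x\ra,\\
\mu^2=\sum_{\text{non-edges }\{j,l\}}|\sigma_j\sigma_l|^2,\qquad
t=\sum_{j\in I}\sigma_j,\qquad
\tau_\alpha=\sigma_{\alpha_1}\sigma_{\alpha_2}\Pi_\alpha y_{\alpha_1}.
\end{gather*}
The polynomial $Q$ is real. We say that the index $i$ is \emph{dominant} at $z$ if $|\sigma_i|\ge\frac12\max_j|\sigma_j|$.

\begin{lemma}\label{lm:alg}
The difference $Q-|y_i|^2$ is a sum of terms $\pm\sigma_j^3\bar\sigma_l^3\la Hx,x\ra$ with $H$ unitary. If $i$ is dominant, then $|\sigma_j\sigma_l|\le2\mu$ in each term. If $\sigma$ is supported on an edge containing $i$, then $Q=|y_i|^2$.
\end{lemma}

\begin{proof}
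We have $|y_i|^2=\sum_{j,l\in\mathcal N(i)}\sigma_j^3\bar\sigma_l^3\la\gamma_{li}\gamma_{ij}x,x\ra$. The terms with $j=l$, $j=i$ or $l=i$ also occur in $Q$. Because there are no triangles, only two kinds of terms survive in the difference. In the first kind, $\{j,l\}$ is a non-edge, so $|\sigma_j\sigma_l|\le\mu$. In the second kind, one index, say $l$, lies outside $\mathcal N(i)$. Then $|\sigma_j\sigma_l|\le2|\sigma_i\sigma_l|\le2\mu$ if $i$ is dominant. Both kinds vanish when $\sigma$ is supported on an edge containing $i$.
\end{proof}

Add a variable $s$, write $Z=(s,z)\in\C^{n-1}$, and put
\[
G=|s|^{2M-10}\mu^2|Z|^6,\qquad \Phi=|s|^{2M}+|z|^{2M}.
\]
For a large integer $A$, define
\begin{equation}\label{P}
P=|s|^{2M-8}Q+A(G+\Phi)+|s|^{2M-2}|t|^2+|s|^{2M-12}\sum_\alpha|\tau_\alpha|^2+|Z|^{2M+2},
\end{equation}
and let
\[
\Om=\{(Z,w)\in\C^{n-1}\times\C:\rho:=|w|^2+P(Z)-1<0\}.
\]
The polynomial $P^0=P-|Z|^{2M+2}$ is homogeneous of degree $2M$. Let $P_i$ be the polynomial obtained from $P$ on replacing $Q$ by $|y_i|^2$. It is a sum of squared moduli of holomorphic polynomials.

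\subsection{The Levi form}

\begin{lemma}\label{lm:levi}
If $A$ is large, then $P^0\ge0$, and $L_P\ge\frac12L_{P_i}$ wherever $i$ is dominant. In particular, $P$ is plurisubharmonic.
\end{lemma}

\begin{proof}
Assume that $Z\ne0$ and that $i$ is dominant. By Lemma \ref{lm:alg}, $P-P_i$ is a sum of terms $\pm\la f,g\ra$, where
\[
f=s^{M-4}\sigma_j^3Hx,\qquad g=s^{M-4}\sigma_l^3x,\qquad |\sigma_j\sigma_l|\le2\mu.
\]
The Levi form of $\la f,g\ra$ is $\la df(v),dg(v)\ra$. We have $|df(v)|\les|s|^{M-5}|\sigma_j|^2|Z|^2|v|$, and similarly for $g$. Hence, with constants independent of $A$,
\begin{equation}\label{err}
|P-P_i|\les G,\qquad |L_{P-P_i}(v)|\les G\,|v|^2/|Z|^2.
\end{equation}

Write $v=v^\perp+cZ$ with $v^\perp\perp Z$. Off its zero set, the logarithm of each summand $|s^{M-5}\sigma_j\sigma_l|^2|Z|^6$ of $G$ has Levi form $3|v^\perp|^2/|Z|^2$. It follows that
\[
L_G(v)\ge3G|v^\perp|^2/|Z|^2.
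\]
Since $\Phi$ is a sum of squares, $|\p\Phi(v)|^2\le\Phi L_\Phi(v)$. Moreover,
\[
\p\Phi(Z)=M\Phi,\qquad \Phi\approx|Z|^{2M},\qquad |\p\Phi(v^\perp)|\les|Z|^{2M-1}|v^\perp|.
\]
Therefore $|c|^2\les L_\Phi(v)/\Phi+|v^\perp|^2/|Z|^2$. As $G\les\Phi$, we obtain
\[
G|v|^2/|Z|^2\les L_G(v)+L_\Phi(v).
\]
For large $A$, both errors in \eqref{err} are thus absorbed by half of the term $A(G+\Phi)$.
\end{proof}

We fix such an $A$ from now on.

\begin{proposition}\label{pr:domain}
The set $\Om$ is a bounded pseudoconvex domain with smooth boundary. It is strongly pseudoconvex off the circle $\{Z=0,\ |w|=1\}$. At points of this circle it is $h$-extendible, with multitype $(1,2M,\dots,2M)$.
\end{proposition}

\begin{proof}
Since $P^0\ge0$, the set $\Om$ is bounded and starlike. The radial derivative of $\rho$ is
\[
2|w|^2+2MP^0+(2M+2)|Z|^{2M+2},
\]
which is at least $2$ on $b\Om$. By Lemma \ref{lm:levi}, $\rho$ is plurisubharmonic, and strictly so for $Z\neq0$.

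Let $f(\lambda)=(s,z,w)(\lambda)$ be a holomorphic curve of multiplicity $e$ through a point of the circle. Near $\lambda=0$,
\[
\Delta(\rho\circ f)\ges|w'|^2+|s|^{2M-2}|s'|^2+|z|^{2M-2}|z'|^2\ges|\lambda|^{2Me-2}.
\]
So the D'Angelo types satisfy $\Delta_q\le\Delta_1\le2M$. On the other hand, $P=O(|Z|^{2M})$, so the Catlin multitype $(m_1,\dots,m_n)$ is lexicographically at least $(1,2M,\dots,2M)$. Catlin's inequality $m_{n-q+1}\le\Delta_q$ \cite{Ca84} now forces equality throughout.
\end{proof}

For $s\ne0$ we use the coordinates $(s,\zeta)$, where $\zeta=z/s$. In them,
\begin{equation}\label{chart}
P=|s|^{2M}\Big(Q+A\mu^2(1+|\zeta|^2)^3+A+A|\zeta|^{2M}+|t|^2+\sum_\alpha|\tau_\alpha|^2+|s|^2(1+|\zeta|^2)^{M+1}\Big),
\end{equation}
where $Q,\mu,t,\tau_\alpha$ are now evaluated at $\zeta$. In this chart we write $\zeta=(\sigma,x)$.

\begin{lemma}\label{lm:metric}
We have $|d(s^M)|^2\les L_P$ everywhere. If $s\neq0$, $|\zeta|\le1$ and $i$ is dominant, then
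\[
|\zeta|^{2M-2}|d\zeta|^2+|dt|^2+\sum_{\text{\rm non-edges}}|d(\sigma_j\sigma_l)|^2+\sum_\alpha|d\tau_\alpha|^2+|dy_i|^2\les|s|^{-2M}L_P .
\]
\end{lemma}

\begin{proof}
Let $f(\zeta)$ be $1$, or $t$, or a product $\sigma_j\sigma_l$ over a non-edge, or a component of $\tau_\alpha$ or $y_i$, or a monomial of degree $M$. A constant multiple of $s^Mf(\zeta)$ is one of the holomorphic polynomials whose squared moduli add up to $P_i$. So $|d(s^Mf)|^2\les L_P$ by Lemma \ref{lm:levi}. Now use the identity $s^Mdf=d(s^Mf)-f\,d(s^M)$. The monomials of degree $M$ give the first term on the left.
\end{proof}

\section{Estimates on the Bergman kernel}\label{sec:kernel}

Let $\mathcal D=\{P<1\}\subset\C^{n-1}$, a bounded pseudoconvex domain. Put $\varphi_j=-(j+1)\log(1-P)$, and let $K_j$ be the reproducing kernel of the holomorphic functions in $L^2(\mathcal D,e^{-\varphi_j})$. Expansion in powers of $w$ gives the standard formula \cite{Li89}
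\begin{equation}\label{series}
K\big((Z,w),(Z',w')\big)=\sum_{j\ge0}\frac{j+1}{\pi}\,(w\bar w')^jK_j(Z,Z').
\end{equation}
The mean value inequality and Cauchy's estimates give
\begin{equation}\label{crude}
|\p_p^\beta K(p,q)|\les\delta^{-2n-|\beta|}\qquad\text{if }\rho(p),\rho(q)\le-\delta/2.
\end{equation}

\subsection{The upper bound}
Define the length of a path $\Gamma$ in $\C^{n-1}$ as $\int L_P(\Gamma')^{1/2}$, and let $D(Z,Z')$ be the associated distance. The next estimate is of Agmon type. It is a variant of results of Christ \cite{Ch91}, Delin \cite{De98}, and Berndtsson and Charpentier \cite{BC00}. We include the proof.

\begin{proposition}\label{pr:upper}
Let $p=(Z,w)$ and $q=(Z',w')$ be points of $\Om$ with $P(Z),P(Z')\le\frac12$ and $|w|\ge\frac12$. Then
\[
[K]_N(p,q)\les\min\{1,D(Z,Z')\}^{-2(N+2n)}.
\]
\end{proposition}

\begin{proof}
Fix $j$ and work in $L^2(\mathcal D,e^{-\varphi_j})$. Let $\Pi$ be the projection onto the holomorphic functions. The function $\psi=\sqrt j\,D(\cdot,Z')$ is bounded and Lipschitz on $\mathcal D$. Almost everywhere it satisfies
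\[
|\p\psi(v)|^2\le\tfrac14\,jL_P(v)\le\tfrac14L_{\varphi_j}(v).
\]
By Theorem \ref{A:hor}, every holomorphic $h$ in this space satisfies
\begin{equation}\label{angle}
\|(\mathrm{Id}-\Pi)(e^{\pm\psi}h)\|\le\tfrac12\|e^{\pm\psi}h\|.
\end{equation}

Put $X=e^\psi K_j(\cdot,Z')$. The operator $g\mapsto\Pi(e^{-\psi}g)$ is self-adjoint and bounded below on the holomorphic functions, so it is invertible. Hence there is a holomorphic $g$ such that $Y=e^{-\psi}g$ satisfies $\Pi Y=\Pi X=:h$. By \eqref{angle},
\[
\|X-h\|^2,\ \|Y-h\|^2\le\tfrac13\|h\|^2,\qquad \|X\|^2,\ \|Y\|^2\le\tfrac43\|h\|^2.
\]
Consequently
\[
|g(Z')|=|\la X,Y\ra|\ge\tfrac23\|h\|^2\ge\tfrac12\|X\|\,\|Y\|.
\]

On the balls of radius $c/(j+1)$ about $Z$ and $Z'$, both $\varphi_j$ and $\psi$ vary by $O(1)$. The mean value inequality at $Z'$ gives $|g(Z')|\les(j+1)^{n-1}e^{\varphi_j(Z')/2}\|Y\|$. Therefore $\|X\|\les(j+1)^{n-1}e^{\varphi_j(Z')/2}$. Cauchy's estimates at $Z$ then give
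\[
|\p_Z^\beta K_j(Z,Z')|\les(j+1)^{|\beta|+2n-2}\,e^{(\varphi_j(Z)+\varphi_j(Z'))/2}\,e^{-\sqrt j\,D(Z,Z')}.
\]
Insert this in \eqref{series}, and use $|w|^2<1-P(Z)$ and $|w'|^2<1-P(Z')$. The result is
\[
[K]_N(p,q)\les\sum_{j\ge0}(j+1)^{N+2n-1}e^{-\sqrt j\,D(Z,Z')},
\]
which implies the assertion.
\end{proof}

\subsection{Two tools for the lower bound}

\begin{lemma}\label{lm:diag}
Let $q=(Z,w)\in\Om$ with $w>0$, $P(Z)\le\frac12$ and $\rho(q)\ge-\delta\ge-\frac14$. Then $|\p_w^NK(p,q)|\ges\delta^{-N}$ at $p=q$.
\end{lemma}

\begin{proof}
Theorem \ref{A:OT} gives $K_j(Z,Z)\ges(1-P(Z))^{-j}$. Also $w^2/(1-P(Z))\ge1-2\delta$. All terms of the differentiated series \eqref{series} are nonnegative at $p=q$. Their sum is therefore at least a constant times
\[
\sum_{j\ge N}\frac{j!}{(j-N)!}(1-2\delta)^j=N!\,(1-2\delta)^N(2\delta)^{-N-1}.\qedhere
\]
\end{proof}

The second tool is a residue argument of the classical Schwarz lemma type. It carries a lower bound from one node of a curve to the next.

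\begin{lemma}\label{lm:res}
Let $\lambda_1,\dots,\lambda_e\in\C\setminus\{0,1\}$ be distinct, and set
\[
W_R=\{\lambda\in\C:|\lambda|\le R,\ |\lambda-\lambda_j|\ge1/R\text{ for all }j\}.
\]
For every integer $L\ge1$, all large $R$, and every $h$ holomorphic near $W_R$,
\[
|h(0)|\le C_L\Big(\max_{l<L(e+1)}|h^{(l)}(1)|+R^{-L}\sup_{W_R}|h|\Big).
\]
\end{lemma}

\begin{proof}
Let $\phi(\lambda)=(\lambda-1)^{e+1}/\prod_j(\lambda-\lambda_j)$. Then $|\phi|\ges R$ on the boundary of $W_R$. So the integral of $h\phi^{-L}\,d\lambda/\lambda$ over this boundary is $O(R^{-L}\sup|h|)$. The integrand has at most two poles in $W_R$. The residue at $0$ is $h(0)\phi(0)^{-L}$. The residue at $1$ is a fixed linear combination of the numbers $h^{(l)}(1)$, $l<L(e+1)$.
\end{proof}

\section{Proof of Theorem \ref{main3}}\label{sec:main3}

The geometric assertions are contained in Proposition \ref{pr:domain}. For small $r>0$, set
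\[
s_r=r^M,\qquad \delta=s_r^{2M}r^{2M-1}=r^\nu,\qquad w_r=\big(1-s_r^{2M}(A+r^2+r^8)-\delta\big)^{1/2}.
\]
Let $e_i$, $i\in I$, be the standard basis of $\C^I$. For a unit vector $v\in\C^k$, let $Z_r(i,v)$ be the point with coordinates $s=s_r$ and $\zeta=(re_i,rv)$. At this point $t=r$, $\mu=0$, $\tau_\alpha=0$ and $y_i=r^4v$. The arcs of the theorem are
\begin{equation}\label{arcs}
p_r(u)=(Z_r(0,u),w_r).
\end{equation}

Suppose that a point $Z$ satisfies $s=s_r$, $t=r$, $\mu=0$, $Q=r^8$, and $\tau_\alpha=0$ for all $\alpha$. Then \eqref{chart} gives
\begin{equation}\label{depth}
\rho(Z,w_r)=-\delta+s_r^{2M}\big(A|\zeta|^{2M}+r^{2M}(1+|\zeta|^2)^{M+1}\big).
\end{equation}
In particular, $-\delta\le\rho(p_r(u))\le-\delta/2$ for small $r$. So $\dist(p_r(u),b\Om)\approx\delta$.

\subsection{Equivalent vectors}
Let $i,j$ be adjacent and let $v$ be a unit vector. We call the passage from $(i,v)$ to $(j,\gamma_{ji}v)$ a \emph{crossing}. A crossing of an unmarked edge is always \emph{allowed}. A crossing of $\{\alpha_1,\alpha_2\}$ is allowed if the vector attached to $\alpha_1$ belongs to $E_\alpha$.

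Going once around the $\alpha$th cycle takes $(0,v)$ to $(0,\gamma_\alpha v)$, and all four crossings are allowed if $v\in E_\alpha$. Therefore, if $u$ and $u'$ are equivalent, finitely many allowed crossings lead from $(0,u)$ to $(0,u')$.

\begin{proof}[Proof of Theorem \ref{main3}{\rm(i)}]
Put $F_N(Z)=\p_w^NK\big((Z,w_r),p_r(u)\big)$. Say that $(i,v)$ has property $(*)_a$ if, for every $N$, there is $c_N>0$ such that
\[
\max_{|\beta|\le a}\big|\p_Z^\beta F_N(Z_r(i,v))\big|\ge c_N\delta^{-N}\qquad\text{for small }r.
\]
By Lemma \ref{lm:diag}, $(0,u)$ has property $(*)_0$. It suffices to prove the following. If $(i,v)$ has property $(*)_a$ and the crossing to $(j,\gamma_{ji}v)$ is allowed, then $(j,\gamma_{ji}v)$ has property $(*)_{a'}$ for some $a'$.

\medskip\noindent\textbf{Step 1. An almost flat curve.}
Let $T(\lambda)=(1-\lambda)^3\,\mathrm{Id}+\lambda^3\gamma_{ij}$. Let $\lambda_1,\dots,\lambda_e$ be the distinct zeros of $\det T$. None of them is $0$ or $1$. Define a rational curve $\Psi(\lambda)$ in $\C^{n-1}$ by
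\[
s=s_r,\qquad \zeta=\big(r(1-\lambda)e_i+r\lambda e_j,\ rT(\lambda)^{-1}v\big).
\]
Then $\Psi(0)=Z_r(i,v)$ and $\Psi(1)=Z_r(j,\gamma_{ji}v)$.

Along the curve we have $t=r$, $\mu=0$, $y_i=r^4v$ and $y_j=r^4\gamma_{ji}v$. Lemma \ref{lm:alg} gives $Q=r^8$. Every $\tau_\alpha$ vanishes: either $\sigma_{\alpha_1}\sigma_{\alpha_2}=0$, or the edge is $\{\alpha_1,\alpha_2\}$ and $y_{\alpha_1}\in E_\alpha$ because the crossing is allowed. So \eqref{depth} holds along $\Psi$.

Take $R=r^{-1/(7M)}$. The matrix $T(\lambda)$ is normal, and its eigenvalues are nonzero polynomials of degree at most three. Hence $|\zeta|\les rR^3$ on $W_R$, and $|\zeta|^{2M}\les r^{2M-6/7}=o(r^{2M-1})$. By \eqref{depth},
\begin{equation}\label{flat}
\rho(\Psi(\lambda),w_r)\le-\delta/2\qquad\text{for }\lambda\in W_R\text{ and small }r.
\end{equation}

\noindent\textbf{Step 2. Propagation.}
Given $N$ and $r$, choose $\beta$ with $|\beta|\le a$ such that $h=(\p_Z^\beta F_N)\circ\Psi$ satisfies $|h(0)|\ge c_N\delta^{-N}$. By \eqref{flat} and \eqref{crude},
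\[
\sup_{W_R}|h|\les\delta^{-N-2n-a}.
\]
Fix $L$ so large that $R^{-L}\delta^{-2n-a}\to0$ as $r\to0$. This choice does not depend on $N$. Lemma \ref{lm:res} gives
\[
\max_{l<L(e+1)}|h^{(l)}(1)|\ges\delta^{-N}.
\]
The derivatives of $\Psi$ at $\lambda=1$ are bounded uniformly in $r$. By the chain rule, $(j,\gamma_{ji}v)$ has property $(*)_{a'}$ with $a'=a+L(e+1)$.
\end{proof}

\subsection{Separated vectors}

\begin{lemma}\label{lm:track}
There are constants $c,C>0$ with the following property. If $r$ is small and
\[
D\big(Z_r(0,u),Z_r(0,u')\big)<c\,s_r^M r^{M-1},
\]
then there is a $(C/r,\,Cr^{M-7})$-chain from $u$ to $u'$.
\end{lemma}

\begin{proof}
Put $\eta=cr^{M-1}$, where $c\le1$ is chosen in Step 1. Let $\Gamma$ be a path from $Z_r(0,u)$ to $Z_r(0,u')$ of length less than $s_r^M\eta$.

\medskip\noindent\textbf{Step 1. The path stays near the network.}
By Lemma \ref{lm:metric}, $s^M$ varies by $O(s_r^M\eta)$ along $\Gamma$. So $|s|\approx s_r$, and we may use the coordinates $(s,\zeta)$.

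Consider the maximal initial part of $\Gamma$ on which $|\zeta|\le1$. On this part, Lemma \ref{lm:metric} and the initial values give
\begin{equation}\label{near}
|t-r|+\mu+\sum_\alpha|\tau_\alpha|\les\eta .
\end{equation}
In particular, $\max_j|\sigma_j|\ge c_0r$ with $c_0=1/(2|I|)$. Hence $|\zeta|\ge c_0r$. By Lemma \ref{lm:metric} again, the Euclidean length traced by $\zeta$ is $O(\eta/r^{M-1})=O(c)$. Fix $c$ so that this length is at most $\frac12$. Then $|\zeta|$ never reaches $1$, and all these bounds hold on the whole of $\Gamma$.

\medskip\noindent\textbf{Step 2. A walk on the graph.}
Divide $\Gamma$ into $O(1/r)$ pieces, on each of which $\zeta$ traces Euclidean length at most $c_0r/4$. To each piece assign an index $i$ for which $|\sigma_i|$ is maximal at its initial point. This index is dominant on the whole piece, so $y_i$ varies there by $O(\eta)$. The first and last pieces have index $0$, because $\sigma=re_0$ at both ends of $\Gamma$.

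Suppose that two consecutive pieces have different indices $i$ and $j$. At their common point, $|\sigma_i|,|\sigma_j|\ges r$, while $\mu\les\eta=o(r^2)$. So $i$ and $j$ are adjacent. Since there are no triangles, every other vertex $l$ forms a non-edge with $i$ or with $j$. Thus $|\sigma_l|\les\eta/r$. The terms with $\sigma_i^3$ and $\sigma_j^3$ cancel in $y_j-\gamma_{ji}y_i$, and so
\begin{equation}\label{jump}
|y_j-\gamma_{ji}y_i|\les(\eta/r)^3\les\eta
\end{equation}
at this point. If the edge is $\{\alpha_1,\alpha_2\}$, then \eqref{near} also gives
\begin{equation}\label{test}
|\Pi_\alpha y_{\alpha_1}|\les\eta/r^2.
\end{equation}

\noindent\textbf{Step 3. The chain.}
Attach the vector $u$ to the first piece. When the index changes from $i$ to $j$, multiply the attached vector by $\gamma_{ji}$; otherwise leave it unchanged. The matrices $\gamma_{ji}$ are unitary, so the errors in Step 2 simply add up. On a piece with index $i$ and attached vector $v$ we therefore have
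\[
|r^{-4}y_i-v|\les r^{-1}\cdot r^{-4}\eta\les r^{M-6}.
\]
The attached vector changes only at marked edges. At such an edge, \eqref{test} shows that the vector attached to $\alpha_1$ lies within $O(r^{M-7})$ of $E_\alpha$. At the end of $\Gamma$ we have $r^{-4}y_0=u'$. So the successive attached vectors form the required chain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}{\rm(ii)}]
Let $J=\lceil C/r\rceil$. Since $b\le M-8$, we have $Cr^{M-7}\le J^{-b}$ for small $r$. As $u$ and $u'$ are $b$-separated, the chain in Lemma \ref{lm:track} cannot exist. Therefore
\[
D\big(Z_r(0,u),Z_r(0,u')\big)^2\ges s_r^{2M}r^{2M-2}=r^{\nu-1}=\delta^{1-1/\nu}.
\]
Proposition \ref{pr:upper} completes the proof.
\end{proof}

By Theorem \ref{main3} and \eqref{crude}, $\kappa(p_r(u'),p_r(u))=1$ in case (i), and $\kappa(p_r(u'),p_r(u))\le1-1/\nu$ in case (ii).

\section{Proof of Theorem \ref{main1} and Corollary \ref{cor1}}\label{sec:main1}

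\begin{proof}[Proof of Theorem \ref{main1}]
Take $k=m=1$, $\gamma_1=\omega$, $E_1=\C$ and $M=12$. Then $n=7$, $\nu=311$ and $\tau_1=0$, and \eqref{P} is the polynomial displayed in the Introduction. Put $p_r=p_r(1)$.

Every power $\omega^j$ is equivalent to $1$, which gives the first assertion. By the Borel--Cantelli lemma, almost every $u$ on the unit circle satisfies
\[
|\omega^j-u|\ge c_u(1+|j|)^{-2}\qquad\text{for all }j\in\Z,
\]
with some $c_u>0$. A chain of length at most $N$ starting at $1$ ends at $\omega^j$ with $|j|\le N$. So $1$ and $u$ are $3$-separated, and Theorem \ref{main3}(ii) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
We may assume that $\eps$ is rational. The map $(r,u)\mapsto p_r(u)$ is semialgebraic, so the set
\[
S=\{u:|u|=1,\ \Theta(p_r(u),p_r)\le\delta^{1-\eps}\text{ for all sufficiently small }r\}
\]
is definable. For $u=\omega^j$, Theorem \ref{main3}(i) and the hypothesis give
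\[
\delta^{-N}\les\Theta(p_r(u),p_r)^{-N-a-C}\qquad\text{for every }N.
\]
Taking $N$ large shows that $u\in S$. Thus $S$ is dense in the circle. A definable subset of the circle is a finite union of points and arcs, so the complement of $S$ is finite.

For the last assertion, take $\eps<\frac1{311}-\frac1{400}$ and compare with Theorem \ref{main3}(ii).
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{sec:main2}

By Theorem \ref{A:Mi}, there is a subgroup $H=\la h_1,\dots,h_d\ra$ of $SL_4(\Z)$ with undecidable membership problem. We simulate multiplication by the generators using counters and zero tests, in the manner of Minsky \cite{Min61}. Each counter is then stored as a power of $\omega$.

\medskip\noindent\textbf{Step 1. Counters.}
Let $\Lambda\cong\Z^{16}$ be the additive group of $4\times4$ integer matrices. A \emph{configuration} is a triple $(q,X,Y)\in\{0,\dots,d\}\times\Lambda\times\Lambda$. For $1\le q\le d$ and each of the sixteen basis matrices $E$, we allow the following moves and their reverses:
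\[
\text{(a) }(0,X,0)\to(q,X,0),\qquad
\text{(b) }(q,X,Y)\to(q,X-E,Y+h_qE),\qquad
\text{(c) }(q,0,Y)\to(0,Y,0).
\]
We claim that $(0,\mathrm{Id},0)$ can be moved to $(0,g,0)$ if and only if $g\in H$.

One move (a), several moves (b) or their reverses, and one move (c) take $(0,X,0)$ to $(0,h_qX,0)$. This proves the ``if'' part. For the converse, assign the matrix $X$ to $(0,X,0)$, and the matrix $X+h_q^{-1}Y$ to $(q,X,Y)$ when $q\ge1$. Moves (a) and (b) preserve this matrix. Move (c) multiplies it on the left by $h_q$. So starting from $(0,\mathrm{Id},0)$, the assigned matrix always lies in $H$.

\medskip\noindent\textbf{Step 2. The system.}
For $X\in\Lambda$, let $\omega^X\in\C^{16}$ be the vector with entries $\omega^{X_{jl}}$. Let $f_0,\dots,f_d$ be the standard basis of $\C^{d+1}$. Encode a configuration by the unit vector
\[
u(q,X,Y)=\tfrac16\,f_q\otimes(1,1,1,1,\omega^X,\omega^Y)\in\C^{d+1}\otimes\C^{36}=\C^k .
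\]
Write the vectors of $\C^{36}$ as $(\xi,\xi',\xi'')\in\C^4\times\C^{16}\times\C^{16}$. Let $V'$ be the subspace on which all entries of $\xi'$ equal $\xi_1$, and define $V''$ in the same way using $\xi''$. Let $\pi_q$ be the permutation matrix that exchanges $f_0$ and $f_q$. To the three kinds of moves we associate the pairs
\begin{enumerate}[(a)]
\item $\big(\pi_q\otimes\mathrm{Id},\ f_0\otimes V''\big)$;
\item $\big(\mathrm{Id}\otimes\operatorname{diag}(1,1,1,1,\omega^{-E},\omega^{h_qE}),\ f_q\otimes\C^{36}\big)$;
\item $\big(\pi_q\otimes U,\ f_q\otimes V'\big)$, where $U$ exchanges $\xi'$ and $\xi''$.
\end{enumerate}
These pairs form a system $(\gamma_\alpha,E_\alpha)$.

Each $\gamma_\alpha^{\pm1}$ sends encoded configurations to encoded configurations, and increases the largest absolute value of a counter by at most a constant. Since $\omega$ is not a root of unity, the encoding is injective. Moreover, an encoded configuration lies in $E_\alpha$ exactly when the corresponding move applies to it, and then $\gamma_\alpha$ performs that move. By Step 1, the vectors $u_{\mathrm{Id}}=u(0,\mathrm{Id},0)$ and $u_g=u(0,g,0)$ are equivalent if and only if $g\in H$.

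\medskip\noindent\textbf{Step 3. Separation.}
Let $b_0$ be the exponent in Theorem \ref{A:Ba}, and put $b=b_0+1$. Fix $g$, and consider an $(N,N^{-b})$-chain from $u_{\mathrm{Id}}$ to $u_g$. Its members are encoded configurations whose counters are $O(N)$.

By Theorem \ref{A:Ba}, the distance from such a vector to any $E_\alpha$, or to $u_g$, is either zero or at least $cN^{-b_0}$. For large $N$ we have $N^{-b}<cN^{-b_0}$. The chain is then an $(N,0)$-chain, and so $g\in H$. Thus $u_{\mathrm{Id}}$ and $u_g$ are $b$-separated whenever $g\notin H$.

\medskip\noindent\textbf{Step 4. Conclusion.}
Apply Theorem \ref{main3} to this system with $M=b+8$. The matrices $\gamma_\alpha$ and $\Pi_\alpha$ have entries in $\mathbb Q(i)$, so the defining function has rational coefficients in real coordinates. Put $p_r^g=p_r(u_g)$, as given by \eqref{arcs}, and $\theta=1-1/\nu$. Then
\[
\kappa(p^g_r,p^{\mathrm{Id}}_r)=1\ \text{ if }g\in H,\qquad\qquad \kappa(p^g_r,p^{\mathrm{Id}}_r)\le\theta\ \text{ if }g\notin H.
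\]
An algorithm distinguishing the two cases would decide membership in $H$. This proves Theorem \ref{main2}. \qed

\section{Appendix}

\begin{theorem}[\cite{Ho65,Dem82}]\label{A:hor}
Let $\varphi$ be smooth and plurisubharmonic on a bounded pseudoconvex domain $\mathcal D$. Let $f$ be a $\bar\p$-closed $(0,1)$-form with locally square integrable coefficients. Suppose that, almost everywhere, $|f(\bar v)|^2\le F\,L_\varphi(v)$ for all $v$, where $F\ge0$ and $\int Fe^{-\varphi}<\infty$. Then $\bar\p u=f$ has a solution with $\int|u|^2e^{-\varphi}\le\int Fe^{-\varphi}$.
\end{theorem}

\begin{theorem}[\cite{OT87}]\label{A:OT}
Let $\varphi$ be continuous and plurisubharmonic on a bounded pseudoconvex domain $\mathcal D$. The reproducing kernel $K_\varphi$ of the holomorphic functions in $L^2(\mathcal D,e^{-\varphi})$ satisfies $K_\varphi(Z,Z)\ge c\,e^{\varphi(Z)}$. The constant $c>0$ depends only on the dimension and the diameter of $\mathcal D$.
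\end{theorem}

\begin{theorem}[\cite{Mi58}]\label{A:Mi}
The product of two free groups of rank two has a finitely generated subgroup with undecidable membership problem. Since this product embeds in $SL_2(\Z)\times SL_2(\Z)$, the same is true of $SL_4(\Z)$.
\end{theorem}

\begin{theorem}[A consequence of Theorem 3.1 in \cite{Ba75}]\label{A:Ba}
Let $\omega$ be an algebraic number of modulus one that is not a root of unity. There are a constant $c>0$ and a positive integer $b_0$ such that $|\omega^j-1|\ge c|j|^{-b_0}$ for all integers $j\ne0$.
\end{theorem}

\end{document}
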